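\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\title[Fourier duality for types]{Fourier duality for types and automorphic forms of $\mathrm{GL}_N$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Afra}{\mathfrak{A}}
\newcommand{\ofra}{\mathfrak{o}}
\newcommand{\U}{\mathbf{U}}
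\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sy}{\mathsf{s}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\blk}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\sblk}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\begin{abstract}
Let $F$ be a local field of characteristic $p$, and let $\pi$ be a ramified supercuspidal representation of $\GL_n(F)$ of conductor $a$. Laumon's local Fourier transform of its parameter defines a supercuspidal representation $\pi'$ of $\GL_a(F)$. We prove that the newvectors of $\pi$, for every level structure of length $a$, are the degenerate Whittaker vectors of $\pi'$ on the first congruence subgroup. This gives $\pi'$ explicitly from a Bushnell--Kutzko type of $\pi$. For the proof we construct the automorphic counterpart of the Fourier--Deligne transform, which turns out to be the Fourier transform on a finite space of matrices. As an application, every wild simple character factors into characters of fields. There is no restriction on $p$ or $n$.
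\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field of residual characteristic $p$. By Bushnell--Kutzko \cite{BK}, every irreducible supercuspidal representation of $\GL_N(F)$ is compactly induced from an extension of a simple type. For odd $p$, Mayeux and Yamamoto \cite{MY} identify the types coming from tame strata with those of Yu \cite{Yu}. Their comparison rests on factoring a simple character into characters of a tower of fields. In their last section they observe that a wild stratum need not have such a tower, and they ask for one formalism covering both constructions. The same obstacle appears on the Galois side, where Bushnell and Henniart \cite{BH1} describe the Langlands correspondence modulo the totally wild case.

From now on $F=k((t))$, where $k$ has $q$ elements and arbitrary characteristic $p$. We compare the representations of two \emph{different} general linear groups. Put $\ofra=k[[t]]$ and $F'=k((u))$. Let $\sigma$ be a ramified irreducible representation of the Weil group $\cW_F$, of dimension $n$ and conductor $a=n+\sw(\sigma)$. Using vanishing cycles, Laumon \cite{Lau} attaches to $\sigma$ an irreducible representation $\cF\sigma$ of $\cW_{F'}$ of dimension $a$. Let $\pi$ and $\pi'$ be the supercuspidal representations of $\GL_n(F)$ and $\GL_a(F')$ with parameters $\sigma$ and $\cF\sigma$.

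An $\ofra$-module $W$ of length $a$ can be used on both sides. On the side of $\GL_n(F)$ it is a level structure. If $\alpha:\ofra^n\to W$ is a surjection, let $\pi^W$ be the space of vectors fixed by
\[
\Gamma_1(W)=\{g\in\GL_n(\ofra)\mid \alpha g=\alpha\}.
\]
If there is no surjection, put $\pi^W=0$. For cyclic $W$ this is the usual line of newvectors. On the side of $\GL_a(F')$, the module $W$ is the space $k^a$ with a nilpotent endomorphism $T$, given by $t$. It defines the character
\[
\psi_T(1+uX)=\psi(\tr TX(0))\quad\text{of}\quad K^1=1+u\M_a(k[[u]]),
\]
where $\psi$ is a fixed nontrivial character of $k$. Let $\pi'^{\psi_T}$ be its eigenspace in $\pi'$. The finite group $\Aut_\ofra(W)$ acts on $\pi^W$ as a subquotient of $\GL_n(\ofra)$, and on $\pi'^{\psi_T}$ as a subgroup of $\GL_a(k)$. Our main theorem says that these two representations agree.

\begin{thm}[Theorem \ref{Main1}]\label{main1}
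For every $\ofra$-module $W$ of length $a$, there is an isomorphism of representations of $\Aut_\ofra(W)$
\[
\pi^W\cong\pi'^{\psi_T}.
\]
\end{thm}

In particular, types can be carried from one group to the other.

\begin{thm}[Theorem \ref{Main2}]\label{main2}
Let $(J,\lambda)$ be a simple type in $\pi$, of level $\nu$, on a lattice chain $(L_j)$ of period $e$. Put $W=L_0/L_{e+\nu}$. Then $W$ has length $a$, and $\lambda$ factors through the image $\bar J$ of $J$ in $\Aut_\ofra(W)$. Moreover:
\begin{enumerate}
\item $(\bar JK^1,\lambda\otimes\psi_T)$ is a type for $\pi'$;
\item $\pi'$ is singled out among its unramified twists by the finite sum \eqref{prime}.
\end{enumerate}
\end{thm}

Both theorems come from a global statement. Let $\cE$ be an irreducible $\ell$-adic sheaf on an open part of the affine $t$-line, ramified at some finite point and with slopes $\le1$ at infinity. Let $\cE'$ be its Fourier--Deligne transform on the $y$-line. Let $\Pi$ and $\Pi'$ be the corresponding cuspidal representations of $\GL_n$ over $k(t)$ and of $\GL_m$ over $k(y)$.

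\begin{thm}[Theorem \ref{Main3}]\label{main3}
Let $W$ be a $k[t]$-module whose characteristic polynomial is the conductor of $\Pi$ at the finite places. Let $V$ be a $k[y]$-module with the same property for $\Pi'$. Put $T=t|_W$ and $Y=-y|_V$. Then the Fourier transforms on the finite spaces $\Hom_k(k^d\oplus V,k^d\oplus W)$, $d\ge0$, induce an isomorphism
\[
\Pi_\infty^{\psi_Y}\otimes\bigotimes_{x\ne\infty}\Pi_x^{W_x}\ \cong\ \Pi_\infty'^{\,\psi_T}\otimes\bigotimes_{x\ne\infty}\Pi_x'^{\,V_x}.
\]
\end{thm}

If $n$ is a power of $p$ and does not divide $\sw(\sigma)$, then $a$ is divisible by a smaller power of $p$ than $n$ is. So $\pi'$ is less wild than $\pi$. This gives a substitute for the missing tower of fields.

\begin{cor}[Corollary \ref{Fact}]
Let $\theta$ be a simple character over $F$, and let $p^r$ be the $p$-part of its ramification index. Alternate the restriction to a tame centralizer, the twist by a character, and the operation of Theorem \ref{main2}. After at most $r$ Fourier steps one reaches the trivial character. The same steps, read backwards on the Galois side, give the restriction to wild inertia of the Langlands parameters attached to $\theta$.
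\end{cor}

The case $r=0$ is the tame case of \cite{MY}.

We mention the closest earlier work. Henniart \cite{He} used $\cF$ to count wild Galois representations, and the idea that $\cF$ reduces wildness is his. Abbes and Saito \cite{AS} compute $\cF\sigma$ for certain monomial $\sigma$ when $p$ is odd, and the preprint \cite{GL3} uses such formulas for $\GL_3$. Wild parameters were described in degree $p$ \cite{Mo} and in Swan conductor one \cite{BH2,IT}, and their ramification was determined in the Carayol case \cite{BH3}. The occurrence of $\Aut_\ofra(W)$ as a stabilizer for $\GL_a(k[u]/u^2)$ is used in \cite{AOPS}. Our model for Theorem \ref{main3} is Harnad's duality for meromorphic connections \cite{Ha,Ya}. We also borrow the Hall algebra description of Hecke operators \cite{Kap}, and the notion of feedback from control theory \cite{HH}.

The paper is organized as follows. In \S\ref{Types} and \S\ref{Laumon} we recall simple types and the Fourier transform of sheaves. In \S\ref{Lemmas} we prove two local lemmas. In \S\ref{Systems} we describe lattices with level structure by matrices, which we call systems. In \S\ref{FormToSys} and \S\ref{SysToForm} we identify newforms with certain functions on systems. The main theorems are proved in \S\ref{Global} and \S\ref{Local}, and the factorization in \S\ref{Wild}. In \S\ref{Remaining} we state what remains open.

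\bigbreak
\noindent{\bfseries Notation.}\quad
Representations are smooth and complex. We fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Sheaves are Weil sheaves, and $k_l$ is the extension of $k$ of degree $l$. Prime elements correspond to geometric Frobenius elements.

For an $n$-dimensional parameter $\sigma$, we write $\pi(\sigma)$ for its image under the Langlands correspondence \cite{LRS}, twisted by $|\det|^{(n-1)/2}$. Thus $L(s,\sigma)=L(s-\frac{n-1}2,\pi(\sigma))$.

For $X\in\End_k(Z)$, let $N_X$ be the $k[t]$-module $Z$ on which $t$ acts by $X$. The primary part of a finite $k[t]$-module $W$ at a closed point $x$ is $W_x$. The notation $K^1$, $\psi_T$ is used for any $k$-space with an endomorphism $T$, with $u=1/t$ or $u=1/y$ at the infinite places.

\section{Simple types by Bushnell and Kutzko}\label{Types}

Let $G=\GL_n(F)$, and let $G^0$ be the subgroup of elements whose determinant is a unit. Outside \S\ref{Wild} we need only the following part of the theory.

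\begin{thm}[{\cite[\S6.2, \S8.4]{BK}, \cite{Bu}}]\label{BKthm}
Let $\pi=\pi(\sigma)$ be an irreducible supercuspidal representation of $G$. There exist:
\begin{enumerate}
\item a lattice chain $(L_j)$ in $F^n$, with order $\Afra$, such that $L_0=\ofra^n$, $tL_j=L_{j+e}$ and $\dim_kL_j/L_{j+1}=f=n/e$;
\item an integer $\nu\ge0$ and a group $J$ with $\U^{\nu+1}(\Afra)\subset J\subset\U(\Afra)$;
\item an element $\varpi$ normalizing $J$, with $\varpi L_j=L_{j+1}$;
\item a representation $\Lambda$ of $\tilde J=\varpi^{\mathbb Z}J$ whose restriction $\lambda$ to $J$ is irreducible and trivial on $\U^{\nu+1}(\Afra)$,
\end{enumerate}
such that $\pi=\cInd_{\tilde J}^G\Lambda$. We have $\sw(\sigma)=f\nu$, and $f$ is the number of unramified characters fixing $\pi$.
\end{thm}

\begin{defn}
Let $\tau$ be an irreducible representation of a compact open subgroup $H$ of $G$. We put $\delta(H,\tau)=\dim\tau/\vol(H)$, where $\vol(1+t\M_n(\ofra))=q^{-n^2}$. We call $(H,\tau)$ a cuspidal type if $\cInd_H^{G^0}\tau$ is irreducible.
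\end{defn}

\begin{lem}\label{degree}
For $\pi$ irreducible and supercuspidal, there is a number $\delta(\pi)>0$ with the following properties.
\begin{enumerate}
\item If $(H,\tau)$ occurs in $\pi$, then $\delta(H,\tau)\ge\delta(\pi)$. Equality holds if and only if $(H,\tau)$ is a cuspidal type.
\item A cuspidal type occurring in $\pi$ occurs once. The irreducible representations containing it are the unramified twists of $\pi$.
\item $(J,\lambda)$ is a cuspidal type.
\end{enumerate}
\end{lem}

\begin{proof}
The restriction of $\pi$ to $G^0$ is a finite sum of distinct, $G$-conjugate, irreducible unitary representations with compactly supported coefficients. Let $\delta(\pi)$ be their formal degree. Embed $\tau$ in a summand $\pi_0$. For a unit vector $v\in\tau$, Schur orthogonality gives
\[
\delta(\pi)^{-1}=\int_{G^0}|\langle gv,v\rangle|^2dg\ge\int_H|\langle gv,v\rangle|^2dg=\delta(H,\tau)^{-1}.
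\]
By polarization, equality means that $g\tau\perp\tau$ for all $g\in G^0\setminus H$, that is, $\pi_0=\cInd_H^{G^0}\tau$. This proves (1). Part (2) follows from Frobenius reciprocity and Clifford theory. Part (3) holds because $\tilde J\cap G^0=J$.
\end{proof}

\begin{lem}\label{smalldepth}
Let $\pi'=\pi(\sigma')$ be a supercuspidal representation of $\GL_a(F')$ with $\sw(\sigma')<a$. Then $\pi'$ contains a cuspidal type $(\Aut(N_T)K^1,\rho\otimes\psi_T)$, where $T\in\M_a(k)$ is nilpotent, $\dim\ker T\ge a-\sw(\sigma')$, and $\rho$ is an irreducible representation of $\Aut(N_T)$.
\end{lem}

\begin{proof}
Apply Theorem \ref{BKthm} to $\pi'$. We have $\nu<e$, so $\U^{\nu+1}(\Afra)$ contains $1+u^2\M_a(k[[u]])$. The representation $\tau$ of $\GL_a(k[[u]])$ induced from $\lambda$ is a cuspidal type. Its space of $\U^{\nu+1}(\Afra)$-fixed vectors is nonzero and stable under $K^1$. Hence it contains a character $\psi_T$ which is trivial on $K^1\cap\U^{\nu+1}(\Afra)$.

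Filter $k^a$ by $\bar L_j=L_j/uL_0$, $0\le j\le e$. The triviality says that $T$ is orthogonal, for the trace form, to all endomorphisms of filtration degree $\ge\nu+1-e$. So $T$ has degree $\ge e-\nu>0$. Thus $T$ is nilpotent and kills $\bar L_\nu$, which has dimension $f(e-\nu)=a-\sw(\sigma')$. The stabilizer of $\psi_T$ is $\Aut(N_T)\ltimes K^1$, and by Clifford theory $\tau$ is induced from some $\rho\otimes\psi_T$.
\end{proof}

\section{Laumon's Fourier transform}\label{Laumon}

\subsection{Sheaves on the affine line}

Let $\cE$ be an irreducible lisse sheaf on a dense open subset of $\A^1=\operatorname{Spec}k[t]$. Its \emph{conductor} is the monic polynomial whose order at each closed point $x\in\A^1$ is the Artin conductor $a_x(\cE)$. We call $\cE$ \emph{admissible} if its conductor is not constant and its slopes at $\infty$ are $\le1$. For $\xi\in k_l$, let $\tau_{\cE,l}(\xi)$ be the trace of the Frobenius of $k_l$ on the stalk at $\xi$ of the middle extension of $\cE$.

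\begin{thm}[{\cite[\S\S1.2--1.4, \S2.3]{Lau}}]\label{globalFT}
Let $\cE$ be admissible, of rank $n$, with conductor of degree $m$. Its Fourier transform is the middle extension of an admissible sheaf $\cE'$ on the $y$-line, of rank $m$, with conductor of degree $n$. We have
\[
\tau_{\cE',l}(\eta)=-\sum_{\xi\in k_l}\tau_{\cE,l}(\xi)\,\psi(\tr_{k_l/k}\xi\eta).
\]
\end{thm}

We write $\cF$ for Laumon's functor $\cF^{(0,\infty')}$.

\begin{thm}[{\cite{Ka}, \cite[2.3.3.1, 2.4.3]{Lau}}]\label{localFT}
Let $\sigma$ be a ramified irreducible representation of $\cW_F$, and put $a=\dim\sigma+\sw(\sigma)$.
\begin{enumerate}
\item There is a lisse sheaf $\cE$ on $\mathbb G_m$, tame at $\infty$, whose local representation at $0$ is $\sigma$. It is admissible, with conductor $t^a$. The local representation of $\cE'$ at $\infty$ is $\cF\sigma$.
\item $\cF\sigma$ is irreducible, of dimension $a$ and Swan conductor $\sw(\sigma)$. The map $\cF$ is injective on isomorphism classes and commutes with unramified twists.
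\end{enumerate}
\end{thm}

\begin{thm}[{\cite[VI.9, VII.5]{Laf}}]\label{Lafforgue}
For every irreducible $\cE$ of rank $n$, there is a cuspidal automorphic representation $\Pi$ of $\GL_n$ over $k(t)$ such that $\Pi_x=\pi(\cE_x)$ at every place $x$. Here $\cE_x$ is the local Weil--Deligne representation.
\end{thm}

\subsection{The Hall algebra}

The Hall algebra of finite $k[t]$-modules has a basis $[N]$ indexed by isomorphism classes. The coefficient of $[N]$ in $[N_1][N_2]$ is the number of submodules of $N$ isomorphic to $N_2$ with quotient isomorphic to $N_1$. This algebra is the polynomial ring in the elements $h_{x,j}=\sum[N]$, where $N$ runs over the $x$-primary modules of length $j\ge1$. The corresponding power sums, defined by $1+\sum_j h_{x,j}z^j=\exp\sum_j p_{x,j}z^j/j$, are
\begin{equation}\label{powersum}
p_{x,j}=\sum_N\ \prod_{i=1}^{g(N)-1}(1-q^{i\deg x})\,[N].
\end{equation}
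The sum is over the same $N$, and $g(N)$ is the minimal number of generators. See \cite[III.3; III.4, Ex.~1; III.7, Ex.~2]{Mac}.

\begin{defn}
Let $\mu_\cE$ be the character of the Hall algebra such that, for every $x$, the sum of $\mu_\cE(N)|N|^{-s}$ over $x$-primary $N$ equals $L(s,\cE_x)$. For a square matrix $X$ over $k$, put $\mu_\cE^\sharp(X)=|\Aut N_X|\,\mu_\cE(N_X)$.
\end{defn}

\begin{prop}\label{HallFT}
For admissible $\cE$ and $X'\in\M_l(k)$, we have
\[
\mu_{\cE'}^\sharp(X')=(-1)^lq^{-l(l-1)/2}\sum_{X\in\M_l(k)}\mu_\cE^\sharp(X)\psi(\tr XX').
\]
\end{prop}

\begin{proof}
Identify $[N_X]$ with the characteristic function of the conjugacy class of $X$. The product is then Harish-Chandra induction. For an invariant function $b$ on $\M_l(k)$ we have $\mu_\cE(b)=|\GL_l(k)|^{-1}\sum_X\mu_\cE^\sharp(X)b(X)$. Put $\mathfrak Fb=(-1)^lq^{-l(l-1)/2}\hat b$, where the hat denotes the unnormalized Fourier transform. We must show that $\mu_{\cE'}=\mu_\cE\circ\mathfrak F$.

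For a twisted Levi subgroup $H$ of $\GL_l$ and in every characteristic, Deligne--Lusztig induction $R_H$ on Lie algebras satisfies
\[
\widehat{R_H\varphi}=(-1)^{l-\operatorname{rk}_kH}q^{(l^2-\dim H)/2}R_H\hat\varphi .
\]
This is a theorem of Letellier, extending work of Springer and Kazhdan; see \cite{Le1} and \cite[\S6.5]{Le2}. For split $H$ it says that $\mathfrak F$ is a homomorphism of algebras. For the torus $H$ with $H(k)=k_l^\times$ it says that $\mathfrak FR_H\varphi=-R_H\hat\varphi$.

The products in \eqref{powersum} are the Green functions of elliptic tori. So for this torus the character formula reads $R_H\varphi=\sum_{\xi\in k_l}\varphi(\xi)p_{x,l/\deg x}$, where $x$ is the closed point below $\xi$. These elements generate the Hall algebra, and $\mu_\cE(R_H\varphi)=\sum_\xi\varphi(\xi)\tau_{\cE,l}(\xi)$. By Theorem \ref{globalFT}, the characters $\mu_{\cE'}$ and $\mu_\cE\circ\mathfrak F$ agree on them.
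\end{proof}

\section{Some lemmas on newvectors and degenerate Whittaker vectors}\label{Lemmas}

The first lemma will be applied to every completion of $k(t)$ at a finite place. Let $L=\ofra^n$, and let $\alpha:L\to W$ be a surjection onto a finite module. Any two such surjections differ by an element of $\GL(L)$. Hence the stabilizer $\Gamma_0(W)$ of $\ker\alpha$ in $\GL(L)$ satisfies $\Gamma_0(W)/\Gamma_1(W)=\Aut_\ofra(W)$.

For a finite module $N$, define $\T_N=\sum\pi(h)$ on $\pi^W$. The sum is over the cosets $h\Gamma_1(W)$ with $h\in\End(L)$, $\alpha h=\alpha$ and $L/hL\cong N$. By $h\mapsto hL$, these cosets correspond to the lattices $L'\subset L$ with $\alpha(L')=W$ and $L/L'\cong N$. So $[N]\mapsto\T_N$ is an action of the Hall algebra. For cyclic $W$, compare the next lemma with \cite{JPSS,KY}.

\begin{lem}\label{new}
Let $\pi$ be an irreducible generic representation of $\GL_n(F)$ of conductor $a$. If $W$ has length less than $a$, then $\pi^W=0$. If $W$ has length $a$, then $\sum_N\T_N|N|^{-s}$ acts on $\pi^W$ by the scalar $L(s-\frac{n-1}2,\pi)$.
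\end{lem}

\begin{proof}
Let $b$ be the length of $W$, suppose $\pi^W\ne0$, and put $z=q^{-s}$. Let $\varphi$ be the characteristic function of $1+\Hom(L,\ker\alpha)$. The sum in the statement is the Godement--Jacquet integral $\int\varphi(h)\pi(h)|\det h|^sdh$, with $\Gamma_1(W)$ of volume one. By \cite[Theorem 3.3]{GJ}, its quotient by $L(s-\frac{n-1}2,\pi)$ is a Laurent polynomial $E(z)$ with coefficients in $\End(\pi^W)$. It is also a power series with constant term $1$.

Take an additive character of $F$ of conductor $\ofra$. By the functional equation, $z^aE(z)$ is a constant multiple of
\[
L(\tfrac{n+1}2-s,\pi^\vee)^{-1}\int\hat\varphi(h)\pi(h^{-1})|\det h|^{n-s}dh .
\]
The first factor is a polynomial in $z^{-1}$. The support of $\hat\varphi$ is $\Hom(\ker\alpha,L)$, where the determinant has valuation $\ge-b$. So $z^aE(z)$ has degree at most $b$ in $z$. Therefore $a\le b$, and $E=1$ if $a=b$.
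\end{proof}

\begin{lem}\label{multone}
Let $Y\in\M_n(k)$ have a cyclic vector. Then $\dim\pi^{\psi_Y}\le1$ for every irreducible representation $\pi$ of $\GL_n(F')$.
\end{lem}

\begin{proof}
We use Gelfand's method to show that the Hecke algebra of $(K^1,\psi_Y)$ is commutative. Choose $S\in\GL_n(k)$ such that the anti-automorphism $\iota(g)=S\,{}^{\mathrm t}g\,S^{-1}$ fixes $Y$. It preserves $K^1$, $\psi_Y$ and the coset $\Omega=Y+u\M_n(k[[u]])$.

Two elements $X_1,X_2\in\Omega$ with the same characteristic polynomial are conjugate under $K^1$. Indeed, take a cyclic vector $v\in k^n$ for $Y$ and the map $X_1^iv\mapsto X_2^iv$, $0\le i<n$.

Suppose that $g$ intertwines $\psi_Y$. By duality for the trace form, $g\Omega g^{-1}$ meets $\Omega$. After multiplying $g$ on the left by an element of $K^1$, we may assume that it commutes with some $X\in\Omega$. Then $g$ is a polynomial in $X$. We have $\iota(X)=\gamma X\gamma^{-1}$ with $\gamma\in K^1$, so $\iota(g)=\gamma g\gamma^{-1}$. Thus $\iota$ acts trivially on the Hecke algebra, which is therefore commutative.
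\end{proof}

\section{Lattices and linear systems}\label{Systems}

Let $V$ be a $k$-space of dimension $n$ with an endomorphism $Y$. Let $W$ be a finite $k[t]$-module, on which $t$ acts by $T$.

\subsection{Automorphic forms as functions on lattices}

Let $\cM$ be the set of pairs $(M,\alpha)$, where $M$ is the $k[t]$-span of a basis of $V((1/t))$ and $\alpha:M\to W$ is a surjection of $k[t]$-modules. If $\cM$ is not empty, then
\[
\cM=\GL_n(k(t))\backslash\GL_n(\A_{k(t)})/\textstyle\prod_{x\ne\infty}\Gamma_1(W_x).
\]
An element $\gamma\in\GL(V((1/t)))$ acts on functions by $(\gamma\phi)(M,\alpha)=\phi(\gamma^{-1}M,\alpha\gamma)$. The Hecke operators are
\[
(\T_N\phi)(M,\alpha)=\sum_{M/M'\cong N,\ \alpha(M')=W}\phi(M',\alpha|_{M'}).
\]

Let $\Pi$ be attached to a sheaf $\cE$ of rank $n$. Let $\cA(\Pi;Y,W)$ be the space of functions $\phi$ on $\cM$ which belong to $\Pi$ and satisfy $\gamma\phi=\psi_Y(\gamma)\phi$ for $\gamma\in K^1$. Thus
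\[
\cA(\Pi;Y,W)=\Pi_\infty^{\psi_Y}\otimes\bigotimes_{x\ne\infty}\Pi_x^{W_x}.
\]

\begin{lem}\label{SMO}
Let $\phi$ be a function on $\cM$ which transforms by $\psi_Y$ under $K^1$. Suppose that $\T_N\phi=\mu_\cE(N)\phi$ for all $N$ supported outside some finite set. Then $\phi\in\cA(\Pi;Y,W)$.
\end{lem}

\begin{proof}
The function $\phi$ is smooth, and it is an eigenvector of almost all spherical Hecke algebras. So it is an automorphic form \cite[\S5]{BJ}, and it has the central character of $\Pi$. If it were not cuspidal, almost all Satake parameters of $\Pi$ would come from a cuspidal representation of a proper Levi subgroup. This contradicts \cite[Theorem 4.4]{JS}. So $\phi$ is a cusp form, and it lies in $\Pi$ by strong multiplicity one.
\end{proof}

\subsection{Systems}

\begin{defn}
A $(V,W)$-system is a finite-dimensional $k$-space $Z$, called the state space, together with a $k$-linear map
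\[
\sy=(A,B,C,D)=\blk ABCD:Z\oplus V\to Z\oplus W .
\]
Let $P_\sy:Z[t]\oplus V[t]\to Z[t]\oplus W$ be the $k[t]$-linear map given on $Z\oplus V$ by
\[
P_\sy(z,v)=(Az+Bv-tz,\ Cz+Dv).
\]
We call $\sy$ controllable if the first component of $P_\sy$ is surjective, and good if $P_\sy$ is surjective. Let $M_\sy$ be the kernel of the first component, and let $\alpha_\sy:M_\sy\to W$ be the restriction of the second.
\end{defn}

On $M_\sy$ we have $z=(t-A)^{-1}Bv$. So $(z,v)\mapsto v$ identifies $M_\sy$ with the kernel of the map $V[t]\to N_A$ induced by $B$. The system is controllable if and only if $Z=\sum_iA^iBV$. It is good if and only if it is controllable and $\alpha_\sy$ is surjective.

For controllable $\sy$, the sequence $0\to M_\sy\to Z[t]\oplus V[t]\to Z[t]\to0$ splits. Hence for every $k[t]$-module $N$ we have an exact sequence
\begin{equation}\label{homseq}
0\to\Hom_k(Z,N)\to\Hom_k(Z\oplus V,N)\to\Hom_{k[t]}(M_\sy,N)\to0,
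\end{equation}
whose first map is $h\mapsto(hA-th,hB)$.

For $h\in\Hom_k(Z,W)$ and $g\in\Hom_k(Z,V)$, put
\[
\sy^h=(A,B,C+hA-Th,D+hB),\qquad \sy_g=(A+Bg,B,C+Dg,D).
\]
These operations compose $P_\sy$ with an automorphism of its target or of its source, so they preserve goodness. Let $\cM^0\subset\cM$ be the set of pairs with $M\subset V[t]$. Part (3) of the next lemma is a known fact about state feedback \cite{HH}.

\begin{lem}\label{dictionary}
\begin{enumerate}
\item The map $\sy\mapsto(M_\sy,\alpha_\sy)$ is a bijection from good systems, modulo isomorphisms of $Z$ and the operations $\sy\mapsto\sy^h$, onto $\cM^0$.
\item Put $\gamma=1+g(t-A-Bg)^{-1}B\in K^1$. Then $(M_{\sy_g},\alpha_{\sy_g})=(\gamma^{-1}M_\sy,\alpha_\sy\gamma)$ and $\psi_Y(\gamma)=\psi(\tr YgB)$.
\item Let $\sy_1$ be good, and let $\gamma\in K^1$ satisfy $\gamma M_{\sy_1}\subset V[t]$. Then $\sy_1=\sy_g$ for some $\sy$ and $g$ which give $\gamma$ by the formula in (2).
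\item Let $(M,\alpha)\in\cM$ and $j\ge1$. If $P\in k[t]$ has large degree, there is $\gamma\equiv1\bmod t^{-j}$ with $\gamma PM\subset V[t]$.
\end{enumerate}
\end{lem}

\begin{proof}
The triple $(Z,A,B)$ is recovered from $N_A=V[t]/M_\sy$. So (1) follows from \eqref{homseq} with $N=W$.

For (2), note that $(z,v)\in M_{\sy_g}$ if and only if $(z,v+gz)\in M_\sy$, and that in this case $v+gz=\gamma v$.

For (3), write $\sy_1=(A_1,B_1,C_1,D_1)$. Extend $\gamma-1:M_{\sy_1}\to V[t]$ to a map $(z,v)\mapsto G(t)z+H(t)v$, with polynomial matrices $G$ and $H$. Divide $G$ on the right by $t-A_1$. Since $(t-A_1)z=B_1v$ on $M_{\sy_1}$, we may assume that $G=g$ is constant. Then $\gamma-1=g(t-A_1)^{-1}B_1+H(t)$, and $\gamma\in K^1$ forces $H=0$. Take $\sy=(\sy_1)_{-g}$.

For (4), write $M=GV[t]$. Let $G_1$ be the polynomial part of the matrix $PG$, and take $\gamma=G_1(PG)^{-1}$.
\end{proof}

\section{Construction of a function on systems from a newform}\label{FormToSys}

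In this section and the next, $\cE$ is admissible of rank $n=\dim V$, and the characteristic polynomial of $T$ is the conductor of $\cE$.

Let $\sy$ have state space $Z$, and let $X\in\End_k(Z_1)$. We write $\sblk\sy crX$ for the system with state space $Z\oplus Z_1$ whose remaining blocks are $c:Z_1\to Z\oplus W$ and $r:Z\oplus V\to Z_1$.

\begin{defn}
Let $\cS(\cE;Y,W)$ be the space of functions $\Phi$ on $(V,W)$-systems which satisfy the following conditions, where $d=\dim Z$ and $l=\dim Z_1$.
\begin{enumerate}
\item[(S1)] $\Phi$ is invariant under isomorphisms of state spaces.
\item[(S2)] $\Phi(\sy^h)=\Phi(\sy)$.
\item[(S3)] $\Phi(\sy_g)=\psi(\tr YgB)\,\Phi(\sy)$.
\item[(S4)] $\sum_r\Phi\sblk\sy0rX=q^{dl}\mu_\cE^\sharp(X)\,\Phi(\sy)$.
\item[(S5)] $\sum_c\Phi\sblk\sy c0X=0$ if $l>0$.
\end{enumerate}
For a function $\phi$ on $\cM$, put $\tilde\phi(\sy)=\phi(M_\sy,\alpha_\sy)$ if $\sy$ is good, and $\tilde\phi(\sy)=0$ otherwise.
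\end{defn}

\begin{lem}\label{hecke}
For every function $\phi$ on $\cM^0$ we have
\[
\sum_r\tilde\phi\blk\sy0rX=q^{dl}\,|\Aut N_X|\ \widetilde{\T_{N_X}\phi}(\sy).
\]
\end{lem}

\begin{proof}
The block $r$ induces a map $\bar r:M_\sy\to N_X$. The enlarged system is good if and only if $\sy$ is controllable and $(\bar r,\alpha_\sy):M_\sy\to N_X\oplus W$ is surjective. Its lattice is $\ker\bar r$, with the restriction of $\alpha_\sy$. So both sides vanish if $\sy$ is not good. If $\sy$ is good, each lattice in the definition of $\T_{N_X}$ comes from $|\Aut N_X|$ maps $\bar r$. By \eqref{homseq}, each $\bar r$ comes from $q^{dl}$ blocks $r$.
\end{proof}

\begin{prop}\label{formtosys}
The map $\phi\mapsto\tilde\phi$ is an injection $\cA(\Pi;Y,W)\to\cS(\cE;Y,W)$.
\end{prop}

\begin{proof}
Conditions (S1)--(S3) follow from Lemma \ref{dictionary}(1),(2). The systems in (S5) are not controllable. By Lemma \ref{new}, every $h_{x,j}$ acts on $\phi$ by $\mu_\cE(h_{x,j})$, including at the ramified points. Hence $\T_N\phi=\mu_\cE(N)\phi$ for all $N$, and Lemma \ref{hecke} gives (S4). Finally, $\phi$ has a central character, so by Lemma \ref{dictionary}(4) it is determined by its values on $\cM^0$.
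\end{proof}

\section{Construction of a newform from a function on systems}\label{SysToForm}

We show that the map of Proposition \ref{formtosys} is surjective. The main point is that every $\Phi\in\cS(\cE;Y,W)$ vanishes on the systems which are not good. Let $\Sigma$ be the support of $W$.

\begin{lem}\label{descent}
Let $W_0\subset W$ be a submodule. Let $\Psi$ be a function on good $(V,W_0)$-systems satisfying (S1)--(S3). Suppose that its extension by zero satisfies (S4) whenever $N_X$ is supported outside $\Sigma$. Then $\Psi$ is the restriction of $\tilde\phi$ for some $\phi\in\cA(\Pi;Y,W_0)$.
\end{lem}

\begin{proof}
We use the sets $\cM^0\subset\cM$ attached to $W_0$. By Lemma \ref{dictionary}(1), $\Psi$ defines a function $\phi$ on $\cM^0$. By Lemma \ref{dictionary}(2),(3), it extends to a function on $K^1\cM^0$ which transforms by $\psi_Y$. This set is stable under passing to sublattices. By Lemma \ref{hecke}, we have $\T_N\phi=\mu_\cE(N)\phi$ on it for $N$ supported outside $\Sigma$.

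Choose an irreducible polynomial $P$ outside $\Sigma$, and put $\omega=\mu_\cE((k[t]/P)^n)$. This is a value of the central character of $\Pi$, so $\omega\ne0$. On $K^1\cM^0$ we have $\phi(PM,\alpha|_{PM})=\omega\phi(M,\alpha)$. By Lemma \ref{dictionary}(4), the formula
\[
\phi(M,\alpha)=\omega^{-j}\phi(P^jM,\alpha|_{P^jM}),\qquad j\gg0,
\]
extends $\phi$ to $\cM$. It preserves the equivariance and the Hecke relations. Now apply Lemma \ref{SMO}.
\end{proof}

\begin{lem}\label{column}
Let $\Phi\in\cS(\cE;Y,W)$ and $\sy=\sblk{\sy_0}c0X$, with state space $Z_0\oplus Z_1$.
\begin{enumerate}
\item If $Z_1\ne0$, and $\coker P_{\sy_0}$ and $N_X$ have disjoint supports, then $\Phi(\sy)=0$.
\item If $\sy_0$ is controllable, then $\Phi(\sy)=\Phi\sblk{\sy_0}{c'}0X$ for some $c'$ with values in $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\sy_0=(A,B,C,D)$. Take linear maps $h_0$, $h_1$, $g$ from $Z_1$ to $Z_0$, $W$, $V$ respectively, extended by zero on $Z_0$. Apply (S1) with $1+h_0$, then (S2) with $-h_1$, then (S3) with $g$. Since $gB=0$, the value of $\Phi$ does not change. The blocks $\sy_0$ and $X$ do not change either, and $c$ is increased by
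\[
(Ah_0-h_0X+Bg,\ Ch_0+Th_1-h_1X+Dg).
\]
As a linear map in $(h_0,h_1,g)$, this has cokernel $\coker P_{\sy_0}\otimes_{k[t]}\Hom_k(N_X,k)$. Under the hypothesis of (1) the cokernel is zero. So $\Phi(\sy)$ is independent of $c$, and it vanishes by (S5). If $\sy_0$ is controllable, the first component alone is surjective for the same reason. This gives (2).
\end{proof}

\begin{thm}\label{model}
The map $\phi\mapsto\tilde\phi$ is an isomorphism $\cA(\Pi;Y,W)\cong\cS(\cE;Y,W)$.
\end{thm}

\begin{proof}
Let $\Phi\in\cS(\cE;Y,W)$. For a system $\sy$, put $N(\sy)=N_A/\sum_iA^iBV$.

First suppose that $N(\sy)$ is not supported in $\Sigma$. Write $\sy=\sblk{\sy_0}c0X$, where $N_X$ is the part of $N(\sy)$ outside $\Sigma$. Then $\coker P_{\sy_0}$ is an extension of $N(\sy_0)$ by a quotient of $W$, so it is supported in $\Sigma$. By Lemma \ref{column}(1),
\begin{equation}\label{outside}
\Phi(\sy)=0\quad\text{if $N(\sy)$ is not supported in $\Sigma$.}
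\end{equation}

Now suppose that $N(\sy)$ is supported in $\Sigma$. Write $\sy=\sblk{\sy_0}c0X$, with $\sy_0$ controllable and $N_X=N(\sy)$. Let $W_0$ be the image of $\alpha_{\sy_0}$. By \eqref{homseq} and (S2), we may assume that $\sy_0$ is a good $(V,W_0)$-system. By Lemma \ref{column}(2), we may assume that $c$ has values in $W$. Fix $X$, $c$ and $W_0$. For every $(V,W_0)$-system $\sy_1$, put
\[
\Psi(\sy_1)=\Phi\blk{\sy_1}c0X.
\]
This function satisfies (S1)--(S3), as one sees by extending $h$ and $g$ by zero on $Z_1$.

We check (S4) for $\Psi$ and an endomorphism $X_2$ of a space $Z_2$, with $N_{X_2}$ supported outside $\Sigma$. The sum in (S4) for $\Phi$ has one more variable than the sum for $\Psi$, namely a block $r_1:Z_1\to Z_2$. Conjugation by $1+h$, with $h:Z_1\to Z_2$, adds $X_2h-hX$ to $r_1$ and changes nothing else. The operators $X$ and $X_2$ have no common eigenvalue, so the terms do not depend on $r_1$. Dividing by $q^{\dim Z_1\dim Z_2}$ gives (S4) for $\Psi$.

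If $\sy_1$ is good and $\sblk{\sy_1}0r{X_2}$ is not, then $\bar r$ is not surjective. The corresponding term vanishes by \eqref{outside}. So Lemma \ref{descent} applies, and $\Psi$ agrees on good systems with $\tilde\phi$ for some $\phi\in\cA(\Pi;Y,W_0)$.

If $W_0\ne W$, this space is zero by Lemma \ref{new}, so $\Phi(\sy)=0$. If $W_0=W$ and $Z_1\ne0$, then $\Phi(\sy)=0$ by Lemma \ref{column}(1). Hence $\Phi$ is supported on good systems. The remaining case $W_0=W$, $Z_1=0$ gives $\Phi=\tilde\phi$.
\end{proof}

\section{Comparison of automorphic forms}\label{Global}

Let $\cE$ be admissible of rank $n$, and let $\cE'$ have rank $m$. Let $\Pi$ and $\Pi'$ be given by Theorem \ref{Lafforgue}. Suppose that the characteristic polynomials of $T$ and $-Y$ are the conductors of $\cE$ and $\cE'$. By Theorem \ref{globalFT}, $\dim W=m$ and $\dim V=n$. We let $y$ act on $V$ by $-Y$. Then \S\S\ref{Systems}--\ref{SysToForm} also apply to $(W,V)$-systems and the variable $y$.

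Let $\Phi$ be a function on $(V,W)$-systems, and let $\sy'\in\Hom_k(Z\oplus W,Z\oplus V)$ with $\dim Z=d$. We put
\begin{gather*}
\hat\Phi(\sy')=\sum_{\sy\in\Hom_k(Z\oplus V,Z\oplus W)}\Phi(\sy)\psi(\tr\sy\sy'),\\
\Phi'(\sy')=\kappa_d\hat\Phi(\sy'),\qquad\text{where }\kappa_d=(-1)^dq^{-d(d-1)/2-dm}.
\end{gather*}

\begin{thm}\label{Main3}
There is an isomorphism
\[
\cA(\Pi;Y,W)\to\cA(\Pi';T,V),\qquad\phi\mapsto\phi',
\]
characterized by $\widetilde{\phi'}=(\tilde\phi)'$. It is natural for isomorphisms of $(V,Y)$ and of $(W,T)$.
\end{thm}

\begin{proof}
By Theorem \ref{model}, it suffices to show that $\Phi\in\cS(\cE;Y,W)$ if and only if $\Phi'\in\cS(\cE';T,V)$. Condition (S1) is clearly preserved. Write $\sy'=(A',B',C',D')$. For $h:Z\to W$ and $g:Z\to V$ we have
\[
\tr(\sy^h\sy')=\tr(\sy\,\sy'_h)-\tr(ThB'),\qquad
\tr(\sy_g\sy')+\tr(YgB)=\tr(\sy\,\sy'^{\,g}).
\]
The second identity uses that $y$ acts by $-Y$. Hence (S2) for $\Phi$ is equivalent to (S3) for $\Phi'$, and (S3) for $\Phi$ is equivalent to (S2) for $\Phi'$.

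Next, the trace of $\sblk\sy crX\sblk{\sy'}{c'}{r'}{X'}$ is $\tr\sy\sy'+\tr cr'+\tr rc'+\tr XX'$. Summing over $r'$ forces $c=0$, so
\[
\sum_{r'}\hat\Phi\blk{\sy'}0{r'}{X'}=q^{l(d+m)}\sum_{\sy,X}\psi(\tr\sy\sy'+\tr XX')\sum_r\Phi\blk\sy0rX.
\]
We have $q^{l(d+m)}\kappa_{d+l}/\kappa_d=(-1)^lq^{-l(l-1)/2}$. By Proposition \ref{HallFT} and Fourier inversion, (S4) for $(\Phi,\cE)$ is equivalent to (S4) for $(\Phi',\cE')$. In the same way, summing over $c'$ forces $r=0$, so (S5) for $\Phi$ is equivalent to (S5) for $\Phi'$.
\end{proof}

\section{Comparison of types}\label{Local}

Let $\sigma$ be a ramified irreducible representation of $\cW_F$ of dimension $n$. Put $a=n+\sw(\sigma)$, $\pi=\pi(\sigma)$ and $\pi'=\pi(\cF\sigma)$. For an $\ofra$-module $W$ of length $a$, we put $T=t|_W$ and regard $\pi'$ as a representation of $\GL(W\otimes_kF')$.

\begin{thm}\label{Main1}
For every $\ofra$-module $W$ of length $a$, the representations $\pi^W$ and $\pi'^{\psi_T}$ of $\Aut_\ofra(W)$ are isomorphic.
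\end{thm}

\begin{proof}
Take $\cE$ as in Theorem \ref{localFT}. Then $\Pi_0=\pi$ and $\Pi'_\infty=\pi'$, and $\Pi$ is unramified outside $\{0,\infty\}$. Let $V$ be the quotient of $k[y]$ by the conductor of $\cE'$. Each $\Pi_x'^{\,V_x}$ is a line, by the theory of newvectors \cite{JPSS}. So Theorem \ref{Main3} gives an $\Aut_\ofra(W)$-isomorphism
\[
\Pi_\infty^{\psi_Y}\otimes\pi^W\cong\pi'^{\psi_T}
\]
for every $W$. The first factor does not depend on $W$, and $\Aut_\ofra(W)$ acts trivially on it. It has dimension at most one by Lemma \ref{multone}. It is nonzero because the right side is nonzero for some $W$, by Lemma \ref{smalldepth}.
\end{proof}

\begin{prop}\label{typestotypes}
Let $W$ have length $a$ and minimal number of generators $n$. Let $\tau$ be an irreducible representation of a subgroup $\bar H$ of $\Aut_\ofra(W)$, and let $H$ be the preimage of $\bar H$ in $\Gamma_0(W)$. Then $(H,\tau)$ is a cuspidal type occurring in $\pi$ if and only if $(\bar HK^1,\tau\otimes\psi_T)$ is a cuspidal type occurring in $\pi'$. For suitable $W$, the simple type $(J,\lambda)$ of $\pi$ has the form $(H,\tau)$.
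\end{prop}

\begin{proof}
We begin with the last assertion. In the notation of Theorem \ref{BKthm}, put $W=L_0/L_{e+\nu}$. It has length $f(e+\nu)=a$, and it needs $n$ generators because $L_{e+\nu}\subset tL_0$. If $bL_0\subset L_{e+\nu}$, then $bL_j\subset L_{j+\nu+1}$ for $0\le j<e$. Hence
\[
\Gamma_1(W)\subset\U^{\nu+1}(\Afra)\subset\ker\lambda,\qquad J\subset\Gamma_0(W).
\]

Now let $W$ be any module as in the statement. By Theorem \ref{Main1}, $(H,\tau)$ occurs in $\pi$ if and only if $(\bar HK^1,\tau\otimes\psi_T)$ occurs in $\pi'$. The group $\Gamma_1(W)=1+\Hom(\ofra^n,\ker\alpha)$ has volume $q^{-na}$, and $K^1$ has volume $q^{-a^2}$. Therefore
\begin{equation}\label{ratio}
\delta(\bar HK^1,\tau\otimes\psi_T)=q^{a^2-na}\,\delta(H,\tau).
\end{equation}

Applying \eqref{ratio} to $(J,\lambda)$ and using Lemma \ref{degree}, we get $\delta(\pi')\le q^{a^2-na}\delta(\pi)$. For the opposite inequality, take the cuspidal type of Lemma \ref{smalldepth}. Its module $N_T$ needs at least $a-\sw(\sigma)=n$ generators. It needs at most $n$, since $\pi^{N_T}\ne0$ by Theorem \ref{Main1}. So \eqref{ratio} applies to it as well, and $\delta(\pi')=q^{a^2-na}\delta(\pi)$. The proposition now follows from \eqref{ratio} and Lemma \ref{degree}(1).
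\end{proof}

We now fix $W=L_0/L_{e+\nu}$. The elements $\varpi$ and $\varpi^{-1}t$ of $\Afra$ act on $W$. Choose a $k$-complement $Q$ of $\varpi W$ in $W$. Let $\mathcal B$ be the set of $b\in\Hom_k(W,Q)$ which are bijective on $\ker(\varpi|_W)$. For $b\in\mathcal B$, the element $\varpi+ub$ lies in $\GL(W\otimes_kF')$, and its determinant has valuation $f$.

\begin{thm}\label{Main2}
Let $\pi=\cInd_{\tilde J}^G\Lambda$ as in Theorem \ref{BKthm}, and put $\bar J=J/\Gamma_1(W)$.
\begin{enumerate}
\item $(\bar JK^1,\lambda\otimes\psi_T)$ is a cuspidal type occurring in $\pi'$.
\item $\pi'$ is the unique irreducible representation with an embedding $i$ of $\lambda\otimes\psi_T$ such that
\begin{equation}\label{prime}
i\circ\Lambda(\varpi)=(-1)^fq^{f(f-1)/2-nf}\sum_{b\in\mathcal B}\psi\bigl(-\tr(b\varpi^{-1}t)\bigr)\,\pi'(\varpi+ub)\circ i .
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
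Part (1) is Proposition \ref{typestotypes}. By Lemma \ref{degree}(2), the representations containing this type are the unramified twists $\chi\pi'$, and $i$ is unique up to a scalar. Twisting multiplies the right side of \eqref{prime} by $\chi(u)^f$. By Theorems \ref{BKthm} and \ref{localFT}(2), we have $\chi\pi'\cong\pi'$ when $\chi(u)^f=1$. So it remains to prove \eqref{prime} for $\pi'$. We keep the global data of the proof of Theorem \ref{Main1}.

\emph{Step 1: the action of $\varpi$ on forms.} Put $\widetilde W=L_0/L_{e+\nu+1}$, with submodules $W_1=L_1/L_{e+\nu+1}$ and $S=L_{e+\nu}/L_{e+\nu+1}$. Lift $Q$ to $\widetilde W$, and choose a $k$-complement $U$ of $S$ in $W_1$. Then $\widetilde W=Q\oplus U\oplus S$ and $W=Q\oplus U$. Let $c:Q\to W_1$ be multiplication by $t$. For $\phi\in\cA(\Pi;Y,W_1)$, define a form of level $W$ by
\[
(R\phi)(M,\alpha)=\sum_{\tilde\alpha}\phi(M_1,\tilde\alpha|_{M_1}),\qquad M_1=\tilde\alpha^{-1}(W_1).
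\]
Here $\tilde\alpha:M\to\widetilde W$ runs over the $q^{nf}$ lifts of $\alpha$. They are surjective because $S\subset t\widetilde W$.

Let $\phi_0\in\cA(\Pi;Y,W)$ correspond to $\phi$ under $\varpi:W\cong W_1$. Then $R\phi=\sum_\gamma\pi(\gamma\varpi)\phi_0$, where $\gamma$ runs over $\Gamma_1(W)/\Gamma_1(\widetilde W)$. If the component of $\phi_0$ at $0$ lies in $\Lambda$, this gives
\begin{equation}\label{Rlocal}
R\phi=q^{nf}\Lambda(\varpi)\phi_0.
\end{equation}

\emph{Step 2: $R$ on systems.} Let $\sy$ be a $(V,W)$-system and $r\in\Hom_k(Z\oplus V,S)$. Let $\sy[r]:Z\oplus Q\oplus V\to Z\oplus Q\oplus W_1$ be equal to $\sy+r$ on $Z\oplus V$ and to $c$ on $Q$. It is a $(V,W_1)$-system with state space $Z\oplus Q$. The map $P_{\sy[r]}$ sends $Q[t]$ isomorphically onto the kernel of $Q[t]\oplus W_1\to\widetilde W$. Hence $\sy[r]$ is good if and only if $\sy$ is. It represents the pair $(M_1,\tilde\alpha|_{M_1})$ for the lift $\tilde\alpha=\alpha_{\sy+r}$. By \eqref{homseq},
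\[
\widetilde{R\phi}(\sy)=q^{-df}\sum_r\tilde\phi(\sy[r]).
\]

Let $\sy'$ be a $(W,V)$-system and $b\in\Hom_k(Z\oplus Q\oplus W_1,Q)$. Let $\sy'[b]$ be the $(W_1,V)$-system with state space $Z\oplus Q$ defined as follows. Its $Q$-component is $b$. Its $(Z\oplus V)$-component is $\sy'$ on $Z\oplus W$ and zero on $S$. Summing over $b$ against $\psi(-\tr bc)$ forces the dual variable to equal $c$ on $Q$. Thus
\[
\sum_b\psi(-\tr bc)\,\hat{\tilde\phi}(\sy'[b])=q^{f(d+f+a)}\sum_{\sy,r}\tilde\phi(\sy[r])\psi(\tr\sy\sy').
\]
Inserting the constants $\kappa_d$ and $\kappa_{d+f}$, we obtain
\begin{equation}\label{Rdual}
\widetilde{(R\phi)'}(\sy')=(-1)^fq^{f(f-1)/2-f(d+f)}\sum_b\psi(-\tr bc)\,\widetilde{\phi'}(\sy'[b]).
\end{equation}

\emph{Step 3: the terms of \eqref{Rdual}.} Suppose that $b$ kills a nonzero vector $w\in S$. Then $\sy'[b]$ kills $w$. So the sum defining $\hat{\tilde\phi}(\sy'[b])$ depends only on the sums of $\tilde\phi$ over all lifts of a given $(V,W_1/kw)$-system. By \eqref{homseq}, each such sum is zero or a multiple of a value of the trace of $\phi$ to level $W_1/kw$. This trace vanishes by Lemma \ref{new}. Therefore only those $b$ which are bijective on $S$ contribute.

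For such $b$, apply (S3) with $g:Z\oplus Q\to S$. There is no phase, since $tS=0$. It follows that the term does not depend on $b|_{Z\oplus Q}$. We take this restriction to be zero, which cancels the factor $q^{-f(d+f)}$.

Define $\gamma_b:W_1\otimes_kF'\to W\otimes_kF'$ by $\gamma_b(w)=\bar w+ub(w)$, where $\bar w$ is the image of $w\in W_1$ in $W$. The state equation of $\sy'[b]$ in $Q$ is $yz_Q=b(w)$, and it can be solved uniquely for the $S$-component of $w$. Hence $\sy'[b]$ is good if and only if $\sy'$ is, and it represents $(\gamma_b^{-1}M_{\sy'},\alpha_{\sy'}\gamma_b)$. So \eqref{Rdual} says that
\[
(R\phi)'=(-1)^fq^{f(f-1)/2}\sum_{b:W_1\to Q}\psi(-\tr bc)\,\gamma_b\phi'
\]
on $\cM^0$, the sum being over the maps $b$ which are bijective on $S$. Both sides are smooth and have the central character of $\Pi'$. By Lemma \ref{dictionary}(4), they agree everywhere.

Finally, $\gamma_b\varpi=\varpi+u(b\varpi)$ with $b\varpi\in\mathcal B$, and $\tr bc=\tr((b\varpi)\varpi^{-1}t)$. Together with \eqref{Rlocal} and the naturality in Theorem \ref{Main3}, this proves \eqref{prime} for the embedding $i:\phi_0\mapsto\phi_0'$.
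\end{proof}

\begin{rem}
Let $\pi=\chi$ be a ramified character of level zero, and take $\varpi=t$. Then $\pi'$ is the tame character $\chi'$ which agrees with $\chi$ on $k^\times$, and \eqref{prime} gives $\chi'(u)=-\chi(t)\sum_{b\in k^\times}\chi(b)^{-1}\psi(b)$. This is the familiar Fourier transform of a Kummer sheaf.
\end{rem}

\section{Factorization of wild simple characters}\label{Wild}

We use endo-classes of simple characters as in \cite{BH1}. If $\Theta$ is the endo-class of a simple character $\theta$ attached to $\beta$, its degree and ramification index are those of $F[\beta]/F$. It is \emph{totally wild} if $F[\beta]/F$ is totally ramified of $p$-power degree. Let $\cG(\Theta)$ be the set of irreducible $\sigma$ of dimension $\deg\Theta$ such that $\pi(\sigma)$ has endo-class $\Theta$. Their common Swan conductor is written $\sw(\Theta)$.

Let $E/F$ be the maximal tame subextension of $F[\beta]/F$. The restriction of $\theta$ to the centralizer of $E$ defines a totally wild endo-class $\Theta^\flat$ over $E$.

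\begin{thm}[{\cite[Ramification Theorem, Tame Parameter Theorem]{BH1}}]\label{BHthm}
\begin{enumerate}
\item Let $\sigma\in\cG(\Theta)$. For every supercuspidal $\pi(\sigma_1)$ of endo-class $\Theta$, the restriction of $\sigma_1$ to wild inertia is a multiple of that of $\sigma$.
\item $\Ind_{E/F}$ is a bijection $\cG(\Theta^\flat)\to\cG(\Theta)$.
\item The tame characters of $E^\times$ act simply transitively on $\cG(\Theta^\flat)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{endo}
Let $\Theta$ be totally wild and nontrivial, of degree $n$. Put $a=n+\sw(\Theta)$. Let $(J,\lambda)$ be a maximal simple type in $\GL_n(F)$ of endo-class $\Theta$. The maximal simple characters in $\GL_a(F')$ which intertwine with $(\bar JK^1,\lambda\otimes\psi_T)$ have a single endo-class $\cF\Theta$, independent of $\lambda$. It has degree and ramification index $a$, and $\cF$ is a bijection $\cG(\Theta)\to\cG(\cF\Theta)$.
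\end{lem}

\begin{proof}
Choose $\sigma\in\cG(\Theta)$ such that $\pi(\sigma)$ contains $\lambda$. Then $\cG(\Theta)$ consists of the twists $\eta\sigma$ by tame characters $\eta$. We have $f=1$ and $J=k^\times J^1$, with $J^1$ a normal pro-$p$ subgroup. By Theorem \ref{Main2}, the representations $\pi(\cF(\eta\sigma))$ contain cuspidal types which all agree on the normal Sylow pro-$p$ subgroup of $\bar JK^1$.

By Mackey's formula, a simple character occurs in $\pi(\cF(\eta\sigma))$ if and only if it intertwines with the corresponding type. Simple characters live on pro-$p$ groups, so this condition does not depend on $\eta$. This defines $\cF\Theta$.

No nontrivial unramified character fixes $\cF\sigma$. So $\cF\Theta$ has degree and ramification index $a$. The supercuspidal representations of $\GL_a(F')$ of endo-class $\cF\Theta$ are therefore determined, up to unramified twist, by their central character on $k^\times$. Replacing $\sigma$ by $\eta\sigma$ multiplies this character by $\eta^n$. Since $n$ is a power of $p$, every character of $k^\times$ is obtained. Hence $\cF$ is onto $\cG(\cF\Theta)$.
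\end{proof}

Let $\Theta_0=\Theta$ be any endo-class over $F_0=F$. Given $\Theta_i$ over $F_i$, we proceed as follows.
\begin{enumerate}
\item Form the tame extension $E_i/F_i$ and the endo-class $\Theta_i^\flat$.
\item Choose a character $\chi_i$ of $E_i^\times$ such that $\Xi_i=\chi_i^{-1}\Theta_i^\flat$ has the least possible Swan conductor. If $\Xi_i$ is trivial, stop.
\item Otherwise choose a prime element of $E_i$. Put $F_{i+1}=k_{E_i}((u))$, where $k_{E_i}$ is the residue field, and $\Theta_{i+1}=\cF\Xi_i$.
\end{enumerate}
Each step is an operation on representations of finite groups. None of them refers to Galois representations.

\begin{cor}\label{Fact}
Let $p^r$ be the $p$-part of the ramification index of $\Theta$. The procedure stops at some index $d\le r$, and
\[
\sigma=\Ind_{E_0/F_0}\Bigl(\chi_0\otimes\cF^{-1}\Ind_{E_1/F_1}\bigl(\chi_1\otimes\cdots\otimes\cF^{-1}\Ind_{E_d/F_d}\chi_d\bigr)\Bigr)
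\]
belongs to $\cG(\Theta)$. On wild inertia, the parameter of every supercuspidal representation of $\GL_N(F)$ of endo-class $\Theta$ is a multiple of $\sigma$.
\end{cor}

\begin{proof}
Let $n_i=\deg\Xi_i$, so that $n_0=p^r$. Suppose that $\Xi_i$ is nontrivial and attached to $\beta$. If $n_i$ divided $\sw(\Xi_i)$, then $\beta$ would be congruent to an element of $E_i$ modulo principal units, because $E_i[\beta]/E_i$ is totally ramified. A twist would then lower the Swan conductor. So $n_i$ does not divide $\sw(\Xi_i)$, and in particular $n_i>1$.

By Lemma \ref{endo}, $n_{i+1}$ is the $p$-part of $n_i+\sw(\Xi_i)$. Hence $n_{i+1}<n_i$, and $d\le r$.

We have $\chi_d\in\cG(\Theta_d^\flat)$, and $\cG(\Theta_i^\flat)=\chi_i\otimes\cG(\Xi_i)$ for all $i$. Descending induction, using Theorem \ref{BHthm}(2) and Lemma \ref{endo}, gives $\sigma\in\cG(\Theta)$. The last assertion is Theorem \ref{BHthm}(1).
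\end{proof}

\begin{rem}
The Jacquet--Langlands correspondence preserves endo-classes \cite{SS,Do}. So the last assertion also holds for S\'echerre's types in the inner forms of $\GL_N(F)$.
\end{rem}

\section{Remaining cases}\label{Remaining}

\begin{rem}
\begin{enumerate}
\item Our method needs a coefficient field, since $W$ must be a $k$-space. We make no claim for finite extensions of $\mathbb Q_p$.
\item Each Fourier step is determined exactly by Theorem \ref{Main2}. Corollary \ref{Fact} does not say which element of $\cG(\Theta)$ belongs to a given extended type. This involves the tame discrepancy characters of \cite{BH1}. They are computed there on units, and we have not computed them at a prime element.
\item Theorem \ref{Main3} assumes slopes $\le1$ at infinity. We have not treated Laumon's transform $\cF^{(\infty,\infty')}$.
\end{enumerate}
\end{rem}

\begin{thebibliography}{99}
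\bibitem{AS} A. Abbes and T. Saito, \emph{Local Fourier transform and epsilon factors}, Compos. Math. \textbf{146} (2010).
\bibitem{AOPS} A.-M. Aubert, U. Onn, A. Prasad and A. Stasinski, \emph{On cuspidal representations of general linear groups over discrete valuation rings}, Israel J. Math. \textbf{175} (2010).
\bibitem{BJ} A. Borel and H. Jacquet, \emph{Automorphic forms and automorphic representations}, Proc. Sympos. Pure Math. \textbf{33}, Part 1 (1979).
\bibitem{Bu} C. J. Bushnell, \emph{Hereditary orders, Gauss sums and supercuspidal representations of $\GL_N$}, J. Reine Angew. Math. \textbf{375/376} (1987).
\bibitem{BH1} C. J. Bushnell and G. Henniart, \emph{To an effective local Langlands correspondence}, Mem. Amer. Math. Soc. \textbf{231} (2014).
\bibitem{BH2} C. J. Bushnell and G. Henniart, \emph{Langlands parameters for epipelagic representations of $\GL_n$}, Math. Ann. \textbf{358} (2014).
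\bibitem{BH3} C. J. Bushnell and G. Henniart, \emph{Local Langlands correspondence and ramification for Carayol representations}, Compos. Math. \textbf{155} (2019).
\bibitem{BK} C. J. Bushnell and P. C. Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Studies 129 (1993).
\bibitem{Do} A. Dotto, \emph{The inertial Jacquet--Langlands correspondence}, J. Reine Angew. Math. \textbf{784} (2022).
\bibitem{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260 (1972).
\bibitem{Ha} J. Harnad, \emph{Dual isomonodromic deformations and moment maps to loop algebras}, Comm. Math. Phys. \textbf{166} (1994).
\bibitem{HH} M. L. J. Hautus and M. Heymann, \emph{Linear feedback: an algebraic approach}, SIAM J. Control Optim. \textbf{16} (1978).
\bibitem{He} G. Henniart, \emph{La conjecture de Langlands locale num\'erique pour $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{21} (1988).
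\bibitem{IT} N. Imai and T. Tsushima, \emph{Local Galois representations of Swan conductor one}, Pacific J. Math. \textbf{326} (2023).
\bibitem{JPSS} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. \textbf{256} (1981); correction by H. Jacquet, Pacific J. Math. \textbf{260} (2012).
\bibitem{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981).
\bibitem{Kap} M. Kapranov, \emph{Eisenstein series and quantum affine algebras}, J. Math. Sci. \textbf{84} (1997).
\bibitem{Ka} N. M. Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier \textbf{36} (1986).
\bibitem{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).
\bibitem{Lau} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987).
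\bibitem{LRS} G. Laumon, M. Rapoport and U. Stuhler, \emph{$\mathscr D$-elliptic sheaves and the Langlands correspondence}, Invent. Math. \textbf{113} (1993).
\bibitem{Le1} E. Letellier, \emph{Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. 1859 (2005).
\bibitem{Le2} E. Letellier, \emph{Quiver varieties and the character ring of general linear groups over finite fields}, J. Eur. Math. Soc. \textbf{15} (2013); arXiv:1103.2759.
\bibitem{GL3} \emph{Local constructions for the local Langlands correspondence for $\GL_3$}, preprint, arXiv:2612.08157 (2026).
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press (1995).
\bibitem{MY} A. Mayeux and Y. Yamamoto, \emph{Comparing Bushnell--Kutzko and S\'echerre's constructions of types for $\GL_N$ and its inner forms with Yu's construction}, arXiv preprint (2021).
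\bibitem{Mo} C. M\oe glin, \emph{Sur la correspondance de Langlands--Kazhdan}, J. Math. Pures Appl. \textbf{69} (1990).
\bibitem{SS} V. S\'echerre and S. Stevens, \emph{Towards an explicit local Jacquet--Langlands correspondence beyond the cuspidal case}, Compos. Math. \textbf{155} (2019).
\bibitem{Ya} D. Yamakawa, \emph{Middle convolution and Harnad duality}, Math. Ann. \textbf{349} (2011).
\bibitem{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001).
\end{thebibliography}

\end{document}
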